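# Twisting in the universal Khovanov theory, and rational concordance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the universal Khovanov complex over $\mathbb Z[H]$ depends on full twists. In any twist family of links, the homology groups together form a finitely generated module over a polynomial ring, with one variable for each eigenvalue of the full twist. Hence the Khovanov polynomials of the family satisfy a linear recurrence, and its torsion has bounded order. The variables also define Hochschild cohomology classes of the arc algebra, which we control by linking numbers. We deduce that Rasmussen's genus bound over a field $\mathbb F$ holds in the double of any $\mathbb F$-homology 4-ball without 3-handles. In particular, in characteristic other than 2, a satellite of a strongly negative amphichiral knot has the same Rasmussen invariant as the corresponding satellite of the unknot.

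## 1 Introduction

Naot [Na] showed that Bar-Natan's geometric complex of a link [BN] reduces to a complex of free $\mathbb Z[H]$-modules. Every Khovanov type theory is obtained from it by a tensor product, and so is Rasmussen's invariant $s_{\mathbb F}$ over any field. Naot asked what algebraic structure lies behind the geometric theory, and how much information it holds. For tangles there is no reduction to a single object, and the structure is richer. We study one part of it, the full twist, in order to address two questions:

*How does the universal complex of a link change as more and more full twists are inserted?*

*Does Rasmussen's invariant obstruct sliceness only in $B^4$, or also in rational homology balls?*

For the Jones polynomial the first question has a simple answer. The full twist on $n$ strands has $\lfloor n/2\rfloor+1$ eigenvalues, so the polynomials of a twist family satisfy a linear recurrence [CK]. For Khovanov homology, one end of the homology is known to stabilize [St, Ro, Wi], and the colored limits are finitely generated over a polynomial ring [Ho]. The whole homology has been described for special families, such as torus links on few strands (see [Ke, CGLS]). Theorem 1 treats all degrees of every twist family, over $\mathbb Z[H]$.

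The Floer-theoretic concordance invariant $\tau$ vanishes on rationally slice knots. The same was once claimed for $s$, but the argument was withdrawn [KM], and the problem is recorded as open even for homotopy balls [FGMW, Ma]. The genus bound is known for null-homologous surfaces in connected sums of $\mathbb{CP}^2$, with the appropriate sign, and in Gluck twists [MMSW]; see also [Re, RW, RSWWZ]. This does not account for the rationally slice knots, since Brod [Br] has found some that are not null-homologously slice in connected sums of both signs. Theorem 2 proves the bound in doubles of rational homology balls without 3-handles, in every characteristic that does not divide the order of $H_1$. These doubles include Kawauchi's manifold, in which all strongly negative amphichiral knots are slice. We do not prove the bound in arbitrary rational homology balls.

In Section 2 we construct one chain map from the identity to the full twist for each eigenvalue. Such *eigenmaps* were introduced by Elias and Hogancamp [EH], and the idea of assembling powers of the full twist into a graded module is due to Gorsky, Neguţ and Rasmussen [GNR]. We obtain the maps over $\mathbb Z[H]$ from a theorem of Ren [Re]. Section 3 proves finite generation.

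In Section 4 we turn the eigenmaps into operators attached to an unknot in the complement of a cable, and show that these depend only on linking numbers. Section 5 shows that they are additive to leading order. This is where the characteristic enters. The method there is that of support varieties [SS].

Section 6 proves the genus bound. The translation of handles into cables and tangles follows [MWW], and the use of infinite twisting for 0-framed meridians is suggested by [SZ]. We end with some comments in Section 7.

## 2 The eigenmaps of the full twist

### 2.1 Notation

We use the dotted form of Bar-Natan's category over $\mathbb Z[H]$, with $\deg H=-2$. A circle carries the algebra $A=\mathbb Z[H][x]/(x^2-Hx)$, with counit $\epsilon(1)=0$, $\epsilon(x)=1$. The complex of a link is $C(L)$. For a marked link, Naot's complex is $\mathcal U(L)=xC(L)\{1\}$.

We work in the homotopy category of bounded complexes of crossingless tangles, and use the same letter for a diagram and its complex. The product $ZZ'$ stacks $Z$ on top of $Z'$. The identity on $n$ strands is $1_n$ or $1$, and $T^\dagger$ is the reflection of $T$ in a horizontal plane. Hom groups include maps of all bidegrees. We use three standard facts:

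- Cups and caps are adjoint.
- $\operatorname{Hom}(1_n,Z)$ is the homology of the closure of $Z$, with quantum degree lowered by $n$.
- Moving a dot past a crossing replaces $x$ by $H-x$, up to homotopy.

Let $\mathcal J_k$ be the triangulated subcategory generated by shifts of diagrams with at most $k$ through strands. Thus $\mathcal J_k=0$ for $k<0$.

Let $F=F_n$ be the left-handed full twist. The *flux* of an orientation of $n$ vertical strands is the number pointing up minus the number pointing down. The normalization of the complex $F$ depends only on the absolute value of the flux.

We also use Lee's theory [BM, Ra, Sa]. Invert $H$ and split the idempotents $x/H$. The complex of a tangle then becomes a sum of *Lee summands*, one for each orientation, compatibly with gluing. Each summand is a single object with endomorphism ring $\mathbb Z[H^{\pm1}]$. Up to shift it is determined by the orientation at the boundary, which the boundary dots detect. A connected cobordism from an oriented knot to a link sends the Lee generator of the knot to a unit times the Lee generator of the induced orientation.

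Over a field, $s_{\mathbb F}(L)-1$ is the largest quantum degree of a class in $H_*(C(L)\otimes\mathbb F)$ that becomes a nonzero multiple of the Lee generator when $H$ is inverted.

### 2.2 The eigenmap lemma

We need the following result of Ren [Re, Theorems 1.1 and 2.1, Corollary 2.2]. Let $0\le k\le n$ with $k\equiv n \pmod 2$. Orient the positive torus link $T=T(n,n)$ with flux $\pm k$, and put $j=k^2-k-n$. In the gradings given by this orientation:

- **(R1)** $Kh^{0,j}(T;\mathbb Z)=\mathbb Z$.
- **(R2)** $Kh^{i,j'}(T;\mathbb Z)=0$ if $i\in\{-1,0\}$ and $j'<j$, and also if $i=1$ and $j'\le j$.
- **(R3)** $s_{\mathbb F}(T)=j+1$ for every field $\mathbb F$.

**Lemma 2.1.** *Normalize $F_n$ using flux $w$, and put*
$$h_k=\tfrac12(k^2-w^2),\qquad j_k=\tfrac12(k^2-3w^2)+k .$$
*In homological degree $h_k$, the group $\operatorname{Hom}(1_n,F_n)$ vanishes in quantum degrees above $j_k$ and is $\mathbb Z$ in degree $j_k$. A generator $\alpha_k$ is invertible on every Lee summand of flux $\pm k$.*

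*Proof.* Changing the flux from $k$ to $w$ shifts $F$ by $\frac12(k^2-w^2)$ in homological degree and by three times as much in quantum degree. So we may take $w=k$.

The closure of $F$ is the mirror of $T$. Therefore maps $1\to F$ of bidegree $(0,-k(k-1))$ correspond to chain maps $C(T)\to\mathbb Z[H]$ of bidegree $(0,-j)$.

Put the differential of $C(T)/H$ in Smith normal form and cancel its unit entries. By (R1) and (R2), the resulting complex has a single generator $y$ in bidegree $(0,j)$. It has none in homological degree $-1$ or $0$ below quantum degree $j$, and none in homological degree $1$ up to quantum degree $j$. Since $y$ represents a class of infinite order modulo $H$, it occurs in the differential of no generator. So the coordinate function $y^*$ is a chain map. It spans the maps of its bidegree, and there are no homotopies in this bidegree and no maps of higher quantum degree. The same holds modulo any prime $p$.

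Fix an orientation of flux $\pm k$. By (R3), over $\mathbb F_p[H]$ there is a class of degree $j$ that is a multiple of its Lee generator and is not divisible by $H$ modulo torsion. Some chain map of degree $(0,-j)$ is nonzero on this class, so $y^*$ is. As this holds for every $p$, the value of $y^*$ on the Lee generator is $\pm$ a power of $H$. ∎

We set $\alpha_k=0$ on fewer than $k$ strands.

**Lemma 2.2.**

1. *If $Z\in\mathcal J_k$, then $Z\cdot\operatorname{Cone}(\alpha_k)\in\mathcal J_{k-2}$.*
2. *$\alpha_kF=F\alpha_k$ as maps $F\to F^2$.*
3. *Let $W$ be a crossing, cup or cap among the twisted strands, or one extra strand crossing over or under all of them. The equivalence $WF\simeq FW$ given by an isotopy takes $W\alpha_k$ to $\pm\alpha_kW$.*

*Proof.* (1) It suffices to take for $Z$ a diagram with only caps and with exactly $k$ through strands. Then $ZF_n\simeq F_kZ$. The top term of $F_kZ$ is $Z$, and its other terms lie in $\mathcal J_{k-2}$. By Lemma 2.1, $Z\alpha_k$ maps $Z$ to this top term with degree zero, so it is an integer multiple of the identity there. The integer is $\pm1$, because the map is invertible on a Lee summand with parallel through strands. Cancelling this component proves the claim.

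(3) By invertibility of crossings, or by adjunction, $\operatorname{Hom}(W,FW)$ is $\operatorname{Hom}(1,F)$ on the smaller number of twisted strands, tensored with at most one copy of $A$ placed in degrees $0$ and $-2$. If that number is less than $k$, the group vanishes in homological degree $h_k$. Otherwise it is $\mathbb Z$ in the relevant bidegree. Both maps generate it, since both are invertible on a Lee summand of flux $k$.

(2) The same argument gives $\alpha_kF=\pm F\alpha_k$. The two maps agree after precomposition with $\alpha_k$, which is invertible on a Lee summand. So the sign is $+$. ∎

## 3 Finite generation of the universal theory under twisting

Let $L$ be a marked oriented link. Take a disc that meets $L$ in $n$ points, with algebraic intersection number $w$. Let $L_m$ be obtained by inserting $m$ left-handed full twists along the disc. Right-handed twists are covered by taking mirror images.

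Let $\Bbbk$ be $\mathbb Z$ or a field, and let $V$ be a finitely generated graded $\Bbbk[H]$-module. Reduced and unreduced Khovanov homology and Bar-Natan homology are all of the form $H_*(\mathcal U\otimes_{\mathbb Z[H]} V)$ [Na, Section 6].

**Theorem 1.** *The sum $\bigoplus_{m\ge0}H_*(\mathcal U(L_m)\otimes V)$ is a finitely generated module over the polynomial ring*
$$\Bbbk[H][\,\alpha_k: 0\le k\le n,\ k\equiv n \bmod 2\,].$$
*Here $\alpha_k$ raises $m$ by one and has bidegree $(h_k,j_k)$.*

*Proof.* For a complex $Z$ on $n$ strands, let $\mathcal M_m(Z)$ be the homology obtained by inserting $ZF^m$ at the disc, and let $\mathcal M(Z)=\bigoplus_{m\ge 0}\mathcal M_m(Z)$. Let $\alpha_k$ act through $ZF^m\alpha_k$. By Lemma 2.2(2) these actions commute, and $ZF^m\alpha_k=Z\alpha_kF^m$. So we have exact sequences, compatible with all the actions,
$$\mathcal M_m(Z)\xrightarrow{\ \alpha_k\ }\mathcal M_{m+1}(Z)\longrightarrow \mathcal M_m(Z\cdot \operatorname{Cone}(\alpha_k)).$$

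Suppose that $\mathcal M(Z\cdot\operatorname{Cone}(\alpha_k))$ is finitely generated. The polynomial ring is noetherian, and $\mathcal M_0(Z)$ is finitely generated over $\Bbbk[H]$. Hence $\mathcal M(Z)/\alpha_k\mathcal M(Z)$ is finitely generated. Induction on $m$ shows that lifts of its generators generate $\mathcal M(Z)$.

By Lemma 2.2(1), the product $\operatorname{Cone}(\alpha_n)\operatorname{Cone}(\alpha_{n-2})\cdots$ of all the cones is contractible. Removing the cones one at a time shows that $\mathcal M(1)$ is finitely generated. ∎

**Corollary 3.1.** *Let $P_m(t,q)$ be the Poincaré polynomial of the Khovanov homology of $L_m$ over a field, and put $\lambda_k=t^{h_k}q^{j_k}$.*

1. *There is a polynomial $Q\in\mathbb Z[t^{\pm1},q^{\pm1}][z]$ with*
$$\sum_{m\ge0}P_m\,z^m=\frac{Q}{\prod_k(1-\lambda_kz)} .$$
2. *For large $m$, the total rank $P_m(1,1)$ is a polynomial in $m$ of degree at most $\lfloor n/2\rfloor$.*
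3. *One positive integer annihilates the torsion of $Kh(L_m;\mathbb Z)$ for all $m$.*
4. *If $w=0$, the $P_m$ converge, as series in $t$, to the rational function $Q|_{z=1}/\prod_{k>0}(1-\lambda_k)$.*

*Proof.* Part (1) is the Hilbert–Serre theorem, and (2) follows from it. For (3), the $\mathbb Z$-torsion is a submodule, so it is finitely generated. For (4), note that $\lambda_0=1$, while the other $\lambda_k$ have positive degree in $t$. ∎

Up to mirror conventions, the limit in (4) is the Poincaré series of Rozansky's homology of the corresponding link in $S^1\times S^2$ [Ro, Wi]. That series is therefore rational.

## 4 Twisting operators on cables

From now on the ground ring is $\mathbb F[H]$, for a field $\mathbb F$. Unless we say otherwise, twists have an even number of strands and flux zero. Then $\alpha_0$ has bidegree $(0,0)$, and $\alpha_k$ has the even homological degree $k^2/2$. For $k=2,4,\dots$ this degree is positive.

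### 4.1 Cabled tangles as bimodules

Fix integers $n_1,\dots,n_r\ge0$ and put $n=\sum n_f$. Take a tangle diagram consisting of $r$ arcs that run from the bottom to the top. Replace the $f$-th arc by a *bundle* of $2n_f$ parallel strands. We also allow full twists across any collection of whole bundles. We call the result a *cabled tangle*, or a *cabled string link* if the bundles return to their original order. We normalize its complex by an orientation with flux zero on each bundle. The choice of orientation does not matter.

Let $\mathcal B$ be the set of cup diagrams that match the points of each bundle among themselves. Put
$$R=\bigoplus_{a,b\in\mathcal B}\operatorname{Hom}(a,b),\qquad M(Z)=\bigoplus_{a,b\in\mathcal B}\operatorname{Hom}^\bullet(a,Zb),$$
where $\operatorname{Hom}^\bullet$ is the complex of maps. The algebra $R$ is a tensor product of Khovanov's arc algebras [Kh]. It is generated by dots and saddles, and it is a symmetric Frobenius algebra over $\mathbb F[H]$. After inverting $H$ it is a product of matrix algebras, one for each orientation with flux zero on every bundle.

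We regard $M(Z)$ as an object of the derived category $\mathcal D$ of graded $R$-bimodules. Then $M(1)=R$, and $M(ab^\dagger)$ is a projective bimodule for $a,b\in\mathcal B$. An object of $\mathcal D$ is *perfect* if it is isomorphic to a bounded complex of finitely generated projective bimodules.

The graded commutative ring $HH^*(R)=\operatorname{End}_{\mathcal D}(R)$ acts on every object of $\mathcal D$ by the left tensor product. Its even elements commute with all morphisms.

**Lemma 4.1.**

1. *For a cabled string link $\Lambda$ we have $M(\Lambda)\cong R$. For a general cabled tangle, $M(\Lambda)$ is the bimodule that permutes the tensor factors of $R$.*
2. *$M(ZZ')\cong M(Z)\otimes^L_RM(Z')$, naturally, when $Z'$ is built from cabled tangles by cones.*
3. *The map $\alpha_0$, applied across whole bundles of a cabled string link, induces an isomorphism in $\mathcal D$.*

*Proof.* (1) To keep the notation simple, suppose that the bundles are not permuted. For $b\in\mathcal B$, pulling the cups along the bundles gives an equivalence $\Lambda b\simeq b$. Hence the homology of $M(\Lambda)$ lies in degree zero. It is $R$, with one action twisted by a graded endomorphism $\theta$ that fixes the idempotents.

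Each strand of $\Lambda$ meets an even number of crossings, so $\theta$ fixes the dots. By degree, $\theta$ multiplies each saddle by a scalar. The scalar is nonzero, since a saddle composed with its reverse is a nonzero expression in dots.

Setting all dots equal to $H$ and inverting $H$ maps $R$ onto a matrix algebra, in which each saddle is a nonzero multiple of a matrix unit. On this algebra $\theta$ fixes the diagonal, so it is conjugation by a diagonal matrix. After rescaling the equivalences $\Lambda b\simeq b$ accordingly, $\theta$ fixes all saddles. Thus $\theta=\mathrm{id}$.

(2) Each $Z'b$ is equivalent to a complex of elements of $\mathcal B$, so this is the Yoneda lemma.

(3) By (1), the map is a central element of $R$ of degree zero, hence a scalar. It is nonzero because $\alpha_0$ is invertible on Lee summands of flux zero. ∎

### 4.2 The operator of an unknot

Let $D$ be a cabled string link with a *box*, that is, a rectangle crossed vertically by some whole bundles in either direction. The box marks an unknot $c$ that encircles these bundles. Let $D(Z)$ denote the result of inserting $Z$ in the box. For $k=2,4,\dots$ define
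$$a_k(D)=M(D(\alpha_0))^{-1}\circ M(D(\alpha_k))\ \in\ HH^{k^2/2}(R).$$
Here we identify $M(D(1))$ with $R$. The choice of identification is irrelevant, since $HH^*(R)$ is graded commutative.

For $S\subset\{1,\dots,r\}$, let $a_k(S)$ be the operator of the following diagram. A cabled braid brings the bundles of $S$ together, they pass upward through the box, and the inverse braid separates them again. By Lemma 4.1, $a_k(S)$ is the class defined by $\alpha_k$ on the tensor factors in $S$, tensored with $1$ on the others. We write $a_k(f)$ for $a_k(\{f\})$.

**Proposition 4.2.** *Suppose that $c$ has linking number $1$ with the arcs in $S$ and $0$ with the other arcs. Then $a_k(D)=\pm a_k(S)$.*

*Proof.* The complement of $c$ has fundamental group $\mathbb Z$. So the two underlying string links are related by crossing changes, changes of framing and isotopies, all in the complement of $c$.

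A crossing change inserts a left-handed full twist on two bundles, read in one direction or the other, up to a change of framing. A change of framing inserts or removes a full twist on one bundle. These twists lie outside the box. The corresponding maps $\alpha_0$ commute with all maps inside the box, and they are invertible in $\mathcal D$ by Lemma 4.1(3). So they preserve $a_k(D)$.

Make an isotopy generic with respect to the disc spanning $c$. It then consists of Reidemeister moves outside the box and of the moves in Lemma 2.2(3). The former commute with the maps in the box. The latter preserve $\alpha_0$ and $\alpha_k$ up to sign. ∎

**Lemma 4.3.** *The tensor product over $R$ of the objects $\operatorname{Cone}(a_k(f)^{m_{k,f}})$, over all $f$ and all $k=2,4,\dots,2n_f$, is perfect for any exponents $m_{k,f}\ge1$.*

*Proof.* The cone of a power is built from cones of the first power, so we may take all exponents to be $1$. By Lemma 4.1, the product is then $M$ of the complex that has $\operatorname{Cone}(\alpha_{2n_f})\cdots\operatorname{Cone}(\alpha_2)$ on the $f$-th bundle. By Lemma 2.2(1), this is equivalent to a complex of diagrams $ab^\dagger$ with $a,b\in\mathcal B$. ∎

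## 5 The algebraic structure underlying the twisting operators

In this section we set $H=0$. Let $\mathsf A_N$ be the arc algebra over $\mathbb F$ on $2N$ points, and put $E(N)=HH^*(\mathsf A_N)$. By the Künneth formula, $HH^*(R/H)=\bigotimes_fE(n_f)$.

**Proposition 5.1.** *Let $S_1,\dots,S_r$ be subsets of $\{1,\dots,r\}$ whose incidence matrix is invertible over $\mathbb F$. In $HH^*(R/H)$, every $a_k(f)$ has a power in the ideal generated by the elements $a_l(S_e)$, for all $l>0$ and all $e$.*

The idea is that $a_k(S)$ is a function of the sum of the parameters carried by the bundles in $S$. The $a_k$ are not additive themselves, so we look for a function of lowest degree, which is.

A *point* of one of these rings is an $\mathbb F$-algebra homomorphism to a field. The degree zero part of $E(N)$ is the center of $\mathsf A_N$. It is local, so every point restricts there to the augmentation.

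**Lemma 5.2.** *A point of $E(N)$ that kills all the $a_k$ kills every element of positive degree.*

*Proof.* Since $\mathsf A_N$ is self-injective, $\operatorname{Ext}^*(\mathsf A_N,Y)$ is finite dimensional for any perfect complex of bimodules $Y$. Apply this to the product of cones in Lemma 4.3, and remove the cones one at a time as in Theorem 1. This shows that $E(N)$ is a finitely generated module over $\mathbb F[a_2,\dots,a_{2N}]$. So each homogeneous element of positive degree has a power in the ideal generated by the $a_k$. ∎

For an idempotent $e$ of an algebra $\mathsf A$, truncation of bimodules gives a ring homomorphism $HH^*(\mathsf A)\to HH^*(e\mathsf Ae)$. Truncation is transitive, and it is compatible with the actions on $Y$ and $eY$ for any complex of modules $Y$. We use two cases.

First, the matchings that respect a division of the points into consecutive blocks give a homomorphism
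$$\Delta\colon E(N_1+\dots+N_p)\to E(N_1)\otimes\dots\otimes E(N_p).$$
By definition, $a_k(S)=\Delta(a_k)$ on the factors in $S$.

Second, let $t$ be a cup diagram from $2N$ points to $2N'$ points. The matchings of the form $tb$ give an idempotent $e_t$ with $e_t\mathsf A_{N'}e_t=\mathsf A_N\otimes \mathsf A_1^{\otimes (N'-N)}$. Truncation, followed by the augmentation on the factors $E(1)$, gives a homomorphism
$$\rho_t\colon E(N')\to E(N).$$
If we forget the actions of the factors $\mathsf A_1$, then $e_tM(Z)e_t=M(t^\dagger Zt)$. So Lemma 2.2(3) gives $\rho_t(a_k)=\pm a_k$.

**Lemma 5.3.** *For a point $\xi$ of $E(N)$, the point $\xi\circ\rho_t$ of $E(N')$ does not depend on $t$.*

*Proof.* By transitivity, it suffices to compare single cups $t$ and $t'$ in adjacent positions. Then $t^\dagger t'$ is the identity tangle, so $e_t\mathsf A_{N+1}e_{t'}\cong\mathsf A_N$ as an $\mathsf A_N$-bimodule. An element $z\in E(N+1)$ therefore induces an element $z'\in E(N)$.

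We can compute $z'$ as the left action on this bimodule of the truncation of $z$, which lies in $E(N)\otimes E(1)$. Once the left action of $\mathsf A_1$ is forgotten, elements of $E(1)$ of positive degree act by zero. The dot of $\mathsf A_1$ acts as a dot of $\mathsf A_N$. Hence $z'\equiv\rho_t(z)$ modulo dots. Using the right action instead gives $z'\equiv\rho_{t'}(z)$. Dots are nilpotent, so $\xi$ kills them. ∎

Thus a point of $E(N)$ *extends* canonically to $E(N')$ for all $N'\ge N$. We keep the same name for its extensions.

*Proof of Proposition 5.1.* Let $\bigotimes_f\xi_f$ be a point of $\bigotimes_fE(n_f)$ that kills all the $a_l(S_e)$. It suffices to show that it kills all the $a_k(f)$. Suppose that it does not.

For $N\ge\max_f n_f$, let $d(N)$ be the least positive degree of an element of $E(N)$ on which some $\xi_f$ is nonzero. The maps $\rho_t$ preserve degree, so $d(N)$ is nondecreasing. It is bounded, because $\rho_t(a_k)=\pm a_k$ and some $\xi_f(a_k)$ is nonzero. Choose $N$ beyond which it is constant, with value $d$. Choose $z\in E(rN)$ of degree $d$ such that the scalars $c_f=\xi_f(z)$ are not all zero.

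Fix $S=S_e$, and consider the point
$$\xi_S=\Big(\bigotimes_{f\in S}\xi_f\Big)\circ\Delta$$
of $E(|S|N)$, formed with blocks of size $N$. By transitivity, it is the extension of the point formed in the same way with blocks of sizes $n_f$. By hypothesis, that point kills every $a_l$. So $\xi_S$ kills every $a_l$, and by Lemma 5.2 it kills the element $z_S=\rho_t(z)\in E(|S|N)$, for any $t$.

Now write $\Delta(z_S)$ as a sum of tensors of homogeneous elements. If a tensor has two factors of positive degree, both have degree less than $d$, and it contributes zero. Consider the tensors whose only factor of positive degree is the $f$-th. The other factors are evaluated by the augmentation, which amounts to filling their blocks with cups. By Lemma 5.3, these tensors contribute $\xi_f(z)=c_f$ in total. Therefore
$$0=\xi_S(z_S)=\sum_{f\in S_e}c_f\qquad\text{for every } e .$$
The incidence matrix is invertible, so all the $c_f$ vanish. This is a contradiction. ∎

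## 6 The genus bound in rational homology balls

All manifolds and surfaces are smooth and oriented. A *2-handlebody* is a compact connected 4-manifold built from handles of index at most two. We return to the ground ring $\mathbb F[H]$.

**Theorem 2.** *Let $N$ be a 2-handlebody with the $\mathbb F$-homology of a point, and let $X=N\cup_\partial -N$ be its double. Let $B\subset X$ be a 4-ball. If a knot $K\subset\partial B$ bounds a connected surface of genus $g$ in $X\setminus\operatorname{int}B$, then*
$$|s_{\mathbb F}(K)|\le 2g .$$

The theorem follows from the next proposition and a divisibility lemma, so we prove these first.

### 6.1 Factoring through a perfect complex

**Proposition 6.1.** *Let $\Phi$ be a cabled string link with $r$ bundles and $r$ boxes. Suppose that the linking numbers of the arcs with the $r$ unknots form a matrix of zeros and ones that is invertible over $\mathbb F$. Let $\varepsilon_e\colon Z_e\to1$ be maps with $Z_e\in\mathcal J_0$. Then the induced map*
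$$M(\Phi(Z_1,\dots,Z_r))\to M(\Phi(1,\dots,1))\cong R$$
*factors through a perfect object.*

*Proof.* For each box, let $\mathcal G$ be the triangulated category generated by the shifts of the powers $F^m$, $m\ge0$. Write $\operatorname{Fib}$ for the cone shifted by $-1$.

**Step 1: We may assume that $Z_e\in\mathcal G\cap\mathcal J_0$.** A cup or cap diagram with no through strands absorbs $F$ without any shift. Hence, for $Z\in\mathcal J_0$, the complexes $ZF^m$, $m\in\mathbb Z$, are all equivalent to complexes in one fixed range of homological degrees. It follows that, for fixed $Y$, the homological degrees of $\operatorname{Hom}(Z,YF^m)$ are bounded independently of $m$.

For $k>0$, the degree of $\alpha_k^{m}\colon 1\to F^m$ tends to infinity with $m$. So any map $Z\to Y$ lifts to $Y\cdot\operatorname{Fib}(\alpha_k^m)$ when $m$ is large. Apply this to $\varepsilon_e$ for each positive $k$ in decreasing order. We find that $\varepsilon_e$ factors through a product of such fibres. This product lies in $\mathcal G$, and it lies in $\mathcal J_0$ by Lemma 2.2(1). We replace $Z_e$ by it.

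Put $\mathcal X=M(\Phi(Z_1,\dots,Z_r))$. Let $S_e$ be the set of arcs that have linking number one with the $e$-th unknot.

**Step 2: Each $a_k(S_e)$ acts nilpotently on $\mathcal X$.** Let $Y=(Y_1,\dots,Y_r)$ be a tuple of objects of $\mathcal G$. Applying $Y_e\alpha_0$ in the $e$-th box induces an isomorphism in $\mathcal D$. This holds for powers of $F$ by Lemma 4.1(3), and it passes to cones. So we can define an endomorphism of $M(\Phi(Y))$, natural in $Y$, by
$$\tilde a=M(\Phi(Y_e\alpha_0))^{-1}\circ M(\Phi(Y_e\alpha_k)).$$

For $Y=(1,\dots,1)$, Proposition 4.2 gives $\tilde a=a$, where $a=\pm a_k(S_e)$. Tuples of powers of $F$ receive maps from this tuple, made of copies of $\alpha_0$, which are isomorphisms in $\mathcal D$. By naturality, $\tilde a=a$ on them too.

If a natural endomorphism is nilpotent on two terms of an exact triangle, it is nilpotent on the third. Therefore $\tilde a-a$ is nilpotent on $M(\Phi(Y))$ for every $Y$, and in particular on $\mathcal X$.

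By naturality, $\tilde a^m$ is the map induced by $Z_e\alpha_k^m\colon Z_e\to Z_eF^m$, followed by an isomorphism. This map vanishes for large $m$, by the degree bound in Step 1. So $\tilde a$ is nilpotent on $\mathcal X$. Since $a$ commutes with $\tilde a$, it is nilpotent as well.

**Step 3: Each $a=a_k(f)$ acts nilpotently on $\mathcal X$.** By Step 2 and Proposition 5.1, some $a^m$ vanishes on the derived reduction of $\mathcal X$ modulo $H$. Hence $a^m=Hb$ for an endomorphism $b$ of $\mathcal X$.

After inverting $H$, the algebra $R$ is a product of matrix algebras, so it has no Hochschild cohomology in positive degrees. Thus $H^ja=0$ for some $j$, and $a^{mj+1}=b^jH^ja=0$ on $\mathcal X$.

**Step 4.** If $a^m$ vanishes on $\mathcal X$, then any map $\mathcal X\to\mathcal Y$ in $\mathcal D$ lifts to $\operatorname{Fib}(a^m)\otimes^L_R\mathcal Y$. Start with $\mathcal Y=R$ and do this for every $a_k(f)$ in turn. The resulting object is perfect by Lemma 4.3. ∎

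### 6.2 The divisibility lemma

A central element $\zeta\in R$ acts on the matrix block of an orientation $\sigma$ by a scalar $\zeta_\sigma$. Recall that $n=\sum n_f$.

**Lemma 6.2.** *Suppose that $\zeta\colon R\to R$ factors in $\mathcal D$ through a perfect object, and that $\zeta_\tau=0$ for all $\tau\ne\sigma$. Then $\zeta_\sigma\in H^{2n}\,\mathbb F[H]$.*

*Proof.* Let $\epsilon$ be the Frobenius form of $R$, with dual bases $u_i$ and $u_i^*$. Projective bimodules are summands of bimodules coinduced from $\mathbb F[H]$, and $R$ is free over $\mathbb F[H]$. So there are no higher Ext groups from $R$ to a projective bimodule. The factorization is therefore realized by chain maps, and $\zeta$ factors through a free bimodule. This gives Higman's formula
$$\zeta=\sum_iu_i\,y\,u_i^*\qquad\text{for some } y\in R.$$

On the block $\tau$ we have $\epsilon=\theta_\tau^{-1}\operatorname{tr}_\tau$ for a scalar $\theta_\tau$. Evaluating $\epsilon$ on a primitive idempotent, which is a product of $n$ factors $x/H$ or $1-x/H$, gives $\theta_\tau=\pm H^n$. Higman's formula reads $\zeta_\tau=\theta_\tau\operatorname{tr}_\tau(y)$. Hence
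$$\zeta_\sigma/H^{2n}=\sum_\tau\zeta_\tau/\theta_\tau^2=\epsilon(y)\in\mathbb F[H].\qquad ∎$$

### 6.3 Proof of Theorem 2

**The handle decomposition.** We may assume that $N$ has one 0-handle. It then has equally many 1-handles and 2-handles, and its cellular boundary matrix is invertible over $\mathbb F$.

Handle slides and cancelling pairs realize all row and column operations on this matrix, and stabilization. For $d\ge1$, the square matrix of size $d+1$ with zeros on the diagonal and ones elsewhere has cokernel $\mathbb Z/d$. By the Smith normal form, we may therefore assume that all entries of the boundary matrix are $0$ or $1$. Let $r$ be its size.

Draw the attaching link of the 2-handles as the closure of a framed string link, with one box for each dotted circle. The double $X$ is obtained by adding a 0-framed meridian to each attaching circle, and then 3-handles and a 4-handle [GS, Example 4.6.3].

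**The surface.** Let $\Sigma$ be the given surface, and put $\chi=1-2g$. After an isotopy, $B$ lies inside the 0-handle and $\Sigma$ misses the 3-handles and the 4-handle. We may also assume that $\Sigma$ meets each 2-handle in parallel copies of the core, and meets the $e$-th 1-handle in $T_e\times[-1,1]$ for a tangle $T_e$.

The numbers of cores, counted with sign, form a cellular cycle. The meridians have zero boundary, and the boundary matrix of $N$ is injective. So $\Sigma$ contains equally many cores of each sign, say $n_f$, in the $f$-th 2-handle of $N$.

The boundaries of these $2n$ cores form the closure of a cabled string link $\Phi$ with boxes. The cores in the meridional handles contribute some number $\nu$ of *belts*, which are unknots that each encircle one bundle.

The part of $\Sigma$ in the 0-handle is a cobordism from $K$ to the closure of $\Phi(T_1T_1^\dagger,\dots,T_rT_r^\dagger)$, together with the belts. Follow it by the cobordisms $T_eT_e^\dagger\to1$ obtained by bending $T_e\times[-1,1]$. The composite is abstractly $\Sigma$ with $2n+\nu$ discs removed. So it is connected, and its map has quantum degree $\chi-2n-\nu$.

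**Removing the belts.** Draw a belt as the closure of one strand making a right-handed loop around its bundle. A left-handed full twist on the bundle together with this strand cancels the loop. It leaves a full twist on the bundle and a split circle.

These strands have flux $\pm1$. By Lemma 2.1, the map $\alpha_1$ that inserts the twist has bidegree $(0,0)$ and is invertible on our Lee summand. Apply it, and cap off the split circle with a disc. Do this for every belt.

All these operations take place outside the boxes. We continue to write $\Phi$ for the resulting cabled string link, whose linking matrix is unchanged.

**The estimate.** Take a class in $H_*(C(K)\otimes\mathbb F)$ of degree $s_{\mathbb F}(K)-1$ that is a nonzero multiple of the Lee generator. Its image under the maps above is a morphism
$$v\colon 1_{2n}\to\Phi(1,\dots,1)$$
of homological degree zero. Its quantum degree is $s_{\mathbb F}(K)-1+\chi-4n$, since passing from the closure to Hom lowers the degree by another $2n$.

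After inverting $H$, the map $v$ is invertible on the Lee summand of the orientation $\sigma$ induced by $\Sigma$, and zero on all the others. So $\zeta=M(v)$ is a central element of $R$ with $\zeta_\sigma\neq0$ and $\zeta_\tau=0$ for $\tau\ne\sigma$.

By construction, $v$ factors through $\Phi(T_1T_1^\dagger,\dots,T_rT_r^\dagger)$, and each $T_eT_e^\dagger$ lies in $\mathcal J_0$. By Proposition 6.1, $\zeta$ factors through a perfect object. By Lemma 6.2, its quantum degree is at most $-4n$. Thus
$$s_{\mathbb F}(K)-1+\chi\le0,$$
that is, $s_{\mathbb F}(K)\le2g$. Reversing the orientation of $X$ gives the same bound for the mirror of $K$, and the theorem follows. ∎

### 6.4 Consequences

**Corollary 6.3.** *Let $W$ be an $\mathbb F$-homology 4-ball with boundary $S^3$ that has a handle decomposition without 3-handles. If $K$ is slice in $W$, then $s_{\mathbb F}(K)=0$.*

*Proof.* The slice disc misses the center of the 4-handle of $W\cup B^4$. So we may push both the disc and the ball $B^4$ into the 2-handlebody $W$, which lies in its double. ∎

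A knot is *strongly negative amphichiral* if an orientation-reversing involution of $S^3$ preserves it and has exactly two fixed points, both on the knot.

**Corollary 6.4.** *Suppose that $\operatorname{char}\mathbb F\ne2$. For every strongly negative amphichiral knot $K$ and every pattern $P$, we have $s_{\mathbb F}(P(K))=s_{\mathbb F}(P(U))$, where $U$ is the unknot.*

*Proof.* Kawauchi [Ka] showed that $K$ is slice in a rational homology ball. Levine [Le] showed that this ball does not depend on $K$, and that it is a punctured copy of
$$X=(S^2\times S^2)\big/\big((u,v)\sim(\bar u,-v)\big),$$
where $u\mapsto\bar u$ is a reflection.

Cut the first sphere into two discs that the reflection preserves. This exhibits $X$ as the double of a disc bundle over $\mathbb{RP}^2$. That bundle is a 2-handlebody with the $\mathbb F$-homology of a point.

So $K$ is concordant to $U$ in $(S^3\times I)\,\#\,X$. The concordance respects the 0-framings, because $H_2(X;\mathbb Q)=0$. Taking satellites along it shows that $P(K)\,\#-P(U)$ is slice in $X$. Now apply Theorem 2 and the additivity of $s_{\mathbb F}$. ∎

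## 7 Further discussion

### 7.1 Comments on the handles

The proof shows that a 2-handle which cancels a 1-handle over $\mathbb F$ imposes no loss in the genus bound. In a general rational homology ball, some 2-handles are instead cancelled by 3-handles. We have no operators for these, except for the meridians that occur in a double.

**Question 1.** *Does $s_{\mathbb Q}$ vanish on every rationally slice knot?*

### 7.2 Comments on the characteristic

The characteristic is used only in the last line of the proof of Proposition 5.1. If $p$ divides the order of $H_1(N)$, the linear system there has nonzero solutions in characteristic $p$. Rasmussen invariants of satellites are known to depend on the characteristic [LZ], so this restriction may be more than a defect of the proof.

**Question 2.** *Is there a satellite of a strongly negative amphichiral knot with $s_{\mathbb F_2}(P(K))\ne s_{\mathbb F_2}(P(U))$?*

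### 7.3 Comments on the classification of complexes

Naot asked for a classification of the complexes over $\mathbb Z[H]$ up to homotopy. Theorem 1 shows that, within one twist family, finitely many generators and relations describe the homology with any given coefficients. It does not describe the homotopy types themselves, and it gives no explicit bound on the number of twists after which the recurrence of Corollary 3.1 holds.

**Question 3.** *Do only finitely many indecomposable complexes, up to shift, occur as summands of the complexes $\mathcal U(L_m)$ in a twist family?*
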